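\documentclass[11pt]{amsart}
\usepackage{amssymb,hyperref}
\newcommand\C{\mathbb C}
\newcommand\Q{\mathbb Q}
\newcommand\Z{\mathbb Z}
\newcommand\LL{\mathbb L}
\newcommand\TT{\mathbb T}
\newcommand\EE{\mathbb E}
\newcommand\cA{\mathcal A}
\newcommand\cE{\mathcal E}
\newcommand\cG{\mathcal G}
\newcommand\cL{\mathcal L}
\newcommand\cM{\mathcal M}
\newcommand\cO{\mathcal O}
\newcommand\cP{\mathcal P}
\newcommand\cS{\mathcal S}
\newcommand\cU{\mathcal U}
\newcommand\DT{\mathsf{DT}}
\newcommand\GW{\mathsf{GW}}
\newcommand\sP{\mathsf P}
\newcommand\Hom{\operatorname{Hom}}
\newcommand\Ext{\operatorname{Ext}}
\newcommand\Pic{\operatorname{Pic}}
\newcommand\Quot{\operatorname{Quot}}
\newcommand\Spec{\operatorname{Spec}}
\newcommand\rk{\operatorname{rk}}
\newcommand\wt{\operatorname{wt}}
\newcommand\val{\operatorname{val}}
\newcommand\pr{\mathrm{pr}}
\newcommand\pt{\mathrm{pt}}
\newcommand\vir{\mathrm{vir}}
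\newcommand\fix{\mathrm{fix}}
\newcommand\mov{\mathrm{mov}}
\numberwithin{equation}{section}
\newtheorem{main}{Theorem}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem*{rmk}{Remark}

\title{Sheaf counting on $K3\times E$ in all divisibilities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We compute the generalised reduced Donaldson-Thomas invariants of the product of a $K3$ surface and an elliptic curve, in positive classes of every rank and every divisibility. They are sums of Fourier coefficients of the inverse Igusa cusp form, with one term for each overlattice of the lattice of charges.

The multiple cover terms come from a localisation formula for $\mu_p$ actions in mixed characteristic.
\end{abstract}
\maketitle

\section*{Introduction}

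Let $S$ be a complex projective $K3$ surface, $E$ an elliptic curve and $X=S\times E$. The class of a sheaf $F$ on $X$ is a pair $\gamma=(v,w)$ of Mukai vectors,
$$
\operatorname{ch}(F)\sqrt{\operatorname{td}_S}=v+w\,[\pt_E],\qquad v=(r,\beta,*),\quad w=(r',\beta',*).
$$
Set $\xi:=r'\beta-r\beta'\in\Pic S$. For the ideal sheaf of a curve this is the class of its projection to $S$. We polarise $X$ by $H+\lambda[\pt_E]$, with $H$ ample on $S$ and $\lambda\gg0$. The group $A=E\times\Pic^0(E)$ acts on Gieseker semistable sheaves. Counting these modulo $A$, with Joyce-Song's weights at the strictly semistable ones, gives the \emph{generalised reduced DT invariant} $\DT(v,w)\in\Q$.

Call $H$ \emph{generic for $v$} if no $D\in\Pic S$ has $D\cdot H=0$ and $-\frac{r^2}4(v^2+2r^2)\le D^2<0$.

\begin{main}\label{main}
Suppose that $r$, $v^2$ and $\xi\cdot H$ are positive and that $H$ is generic for $v$. Then
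$$
\DT(v,w)\ =\ (-1)^{v\cdot w+1}\sum_{\Lambda}\frac{c\big(\frac12w_\Lambda^2,\ \frac12v_\Lambda^2,\ v_\Lambda\cdot w_\Lambda\big)}{[\Lambda:\Z v+\Z w]}\,,
$$
where $\Lambda\subset H^*(S,\Z)$ runs over the lattices containing $\Z v+\Z w$ with finite index.
\end{main}

Here $(v_\Lambda,w_\Lambda)$ is the unique basis of $\Lambda$, oriented like $(v,w)$, with $v_\Lambda\in\Q_{>0}\,v$ and $-\rk v_\Lambda<\rk w_\Lambda\le0$. The integers $c$ are defined by the Igusa cusp form,
$$
\chi_{10}=yq\tilde q\prod_{(m,h,n)>0}(1-y^mq^h\tilde q^n)^{a(4hn-m^2)},\qquad
\frac1{\chi_{10}}=\sum c(h,n,m)\,q^h\tilde q^ny^m.
$$
In the product $h,n\ge0$, with $m<0$ if $h=n=0$, and $\sum a(4n-m^2)y^mq^n=2y^{-1}+20+2y+O(q)$ is the elliptic genus of $S$. Each coefficient of $q^h\tilde q^n$ in $1/\chi_{10}$ is expanded about $y=0$.

Theorem \ref{main} makes no primitivity assumption. For instance if $v,w$ span a primitive sublattice and $p$ is prime then $\DT(pv,pw)$ is a sum of $p+3$ terms, weighted by $1$, by $1/p$ ($p+1$ times) and by $1/p^2$. The closest earlier results are the following.
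\begin{itemize}
\item In rank 1 with $\xi$ primitive, the formula is the Igusa cusp form conjecture of \cite{OP}, proved in \cite{OPi, OS1}. Oberdieck extended it to all $\xi$ in rank 1 \cite[Theorem 1.3]{Ob1}.
\item When $v$ has a fine moduli space of stable sheaves on $S$, Nesterov and Oberdieck \cite{Ne, Ob1} express $\DT(v,w)$ in terms of Gromov-Witten invariants and Quot schemes. A reduction of this case to rank 1 is announced in \cite[Section 1.6]{Ob1}.
\item On $S\times\C$, where there is only one Mukai vector, the multiple cover formula was conjectured by Toda \cite{To} and proved in \cite{MT}. Thomas refined it to $K$-theory \cite{Th}; see \cite{DHKSV} for cohomological $\chi$-independence.
\item For Calabi-Yau 3-folds with $H^1(\cO_X)=0$, the method of \cite{FT} expresses higher rank invariants as polynomials in rank 1 invariants. It does not give closed formulae.
\end{itemize}
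We use the first two of these as input. We know of no earlier computation of these invariants for imprimitive $v$.

The starting point is the theme of \cite{Th}: once multiple covers are subtracted, a sheaf count should see only Mukai pairings. The proof there moves the Mukai vector to a curve class and then crosses walls to reach stable pairs on $S$. That route is closed here, because $v,w$ may span a positive definite lattice while the classes of curves span degenerate ones.

Instead we change the divisibility by deforming through characteristic $p$. A line bundle which is a $p$th power on a $K3$ surface $S_0$ in characteristic $p$ remains a $p$th power on some lifts of $S_0$, but not on others. So moduli spaces for classes of different divisibilities lie in one proper family. Their reduced invariants differ because the cosection used to define them has zeros modulo $p$. We show that these zeros are fixed points of a subgroup $\mu_p\subset A$, and we compute their contribution. It is exactly the multiple cover term.

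This jumping of divisibility is classical \cite{De}, and reduction modulo $p$ is an established tool for curves on $K3$ surfaces \cite{BHT}. No novelty is claimed for the idea of passing through characteristic $p$.

\subsection*{Plan}
In Section \ref{defs} we define the invariants and, following \cite{JS, Th}, trade semistable sheaves for pairs. Section \ref{loc} proves the localisation formula. In Section \ref{mcf} we apply it to pairs, reducing Theorem \ref{main} to the case where $\beta,\beta'$ span a primitive rank 2 sublattice of $\Pic S$. Section \ref{prim} settles that case by a computation with Quot schemes on $S$.

\begin{rmk}
There are no semistable sheaves when $\xi\cdot H<0$. We do not treat $r=0$, $\xi\cdot H=0$, $v^2\le0$ or small $\lambda$. The condition $v^2>0$ is used only in Section \ref{prim}, and it holds whenever $v,w$ span a positive definite lattice. Sums of coefficients of $1/\chi_{10}$ over overlattices also occur in the physics of dyons \cite{BSS, BCP}, with the index in the numerator instead of the denominator.
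\end{rmk}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Reduced DT invariants in all classes}\label{defs}

\subsection{Polarisations}
For a torsion free sheaf $F$ on $X$ put
$$
\mu=\beta\cdot H/r,\qquad\rho=r'/r,\qquad\Delta=\xi\cdot H/r.
$$
Its slope with respect to $H+\lambda[\pt_E]$ is $2\lambda\mu+H^2\rho$, and $2r\Delta=(c_1^2-2r\operatorname{ch}_2)\cdot H$. If $F$ is an extension of $F_1$ and $F_2$ then
\begin{equation}\label{Delta}
\Delta(F)=\Delta(F_1)+\Delta(F_2)-\frac{r_1r_2}r(\mu_1-\mu_2)(\rho_1-\rho_2).
\end{equation}
By the generic fibre of $F$ we mean its restriction to the generic fibre of $X\to E$.

\begin{lem}\label{suit}
For $\lambda>\lambda_0:=r^2H^2|\xi\cdot H|$, slope semistability in class $\gamma$ is independent of $\lambda$. If $F$ is slope semistable then $\xi\cdot H\ge0$, its generic fibre is $\mu$-semistable, and each subsheaf of the same slope has the same $\mu$ and $\rho$. A torsion free sheaf with $\mu$-stable generic fibre is slope stable.
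\end{lem}

\begin{proof}
On subsheaves of $F$, both $\mu$ and $\rho$ are bounded above and have bounded denominators. So the set $J$ of $\lambda$ for which $F$ is semistable is an interval, closed in $(0,\infty)$. At an endpoint of $J$ there is a subsheaf of the same slope and different $\mu$. Whenever such a subsheaf exists for some $\lambda\in J$, the sheaf $F$ is an extension of semistable sheaves and \eqref{Delta} gives
$$
\Delta(F)\ \ge\ \Delta(F_1)+\Delta(F_2)+\frac{2\lambda}{H^2\,r\,r_1r_2}\,.
$$
If $J$ is unbounded then the generic fibre is semistable. In that case $\Delta(F)\ge0$, by restricting to $C\times E$ for a general $C\in|mH|$, $m\gg0$, and applying the relative Bogomolov inequality \cite{Mo}. By induction on the rank, $\Delta\ge0$ whenever $J\ne\emptyset$. The displayed inequality now forces $\lambda\le\lambda_0$. This proves everything, since a sheaf with stable generic fibre is stable for large $\lambda$.
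\end{proof}

From now on $r>0$, $\xi\cdot H>0$ and $\lambda>\lambda_0$.

\subsection{Semistable sheaves}
Let $\mathfrak M_\gamma$ be the stack of Gieseker semistable sheaves and $\cM_\gamma$ its moduli space. Let $\epsilon_\gamma$ be the class $\gamma$ part of Joyce's Hall algebra logarithm of the stack of semistable sheaves of this reduced Hilbert polynomial. Write $\mathsf L$ for the class of the affine line. Integrating $(1-\mathsf L)\epsilon_\gamma$ against the Behrend function of $\mathfrak M_\gamma$, along the fibres of $\mathfrak M_\gamma\to\cM_\gamma$, gives an $A$-invariant constructible function $\mathsf{dt}_\gamma$ \cite[Section 6.2]{JS}. At stable points it is the Behrend function of $\cM_\gamma$.

Fix $x\in S$. The determinants of $R\pr_{E*}(F\otimes\kappa)$, for $\kappa=[\cO_x]$ and $\kappa=[\cO_S]-[\cO_S(-H)]$, define a map
$$
\delta\colon\cM_\gamma\longrightarrow E^2.
$$
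It is equivariant for a homomorphism $A\to E^2$ whose matrix consists of the ranks and degrees of these two complexes. This is an isogeny of degree $(\xi\cdot H)^2$. So $A$ acts with finite stabilisers, and as in \cite{OS2, OPT} we set
\begin{equation}\label{DTdef}
\DT(\gamma):=\int_{[\cM_\gamma/A]}\mathsf{dt}_\gamma\,de\ =\ \frac1{(\xi\cdot H)^2}\int_{\delta^{-1}(\pt)}\mathsf{dt}_\gamma\,de.
\end{equation}

The map $\delta$ is additive in exact sequences. Therefore Behrend weighted integration along its fibres takes Hall products and Poisson brackets to multiples of \emph{convolutions} of constructible functions on $E^2$. This is \cite[Theorem 5.14]{JS}, whose proof is pointwise in the two sheaves being extended; see \cite{Br} for the Poisson formulation and \cite{OS2, OPT} for $H^1(\cO_X)\ne0$.

\begin{lem}\label{conv}
Let $\gamma=\gamma_1+\dots+\gamma_k$, $k\ge2$, be a sum of classes of slope semistable sheaves of equal slope. Let $f_i$ be a constructible function on $E^2$, invariant under the action of $A$ determined by $\gamma_i$. Then $f_1*\dots*f_k=0$.
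\end{lem}

\begin{proof}
By Lemma \ref{suit} and \eqref{Delta} we have $\sum\Delta(\gamma_i)=\Delta(\gamma)>0$. So for some $i$ the action is transitive and $f_i$ is constant. Since $r_j>0$, every $f_j$ is invariant under an elliptic curve and so has integral zero.
\end{proof}

The logarithms formed using Gieseker semistability and slope semistability differ by iterated brackets of the type in Lemma \ref{conv}. So either may be used in \eqref{DTdef}. It follows that
\begin{equation}\label{twist}
\DT(\gamma)\text{ is independent of $\lambda$ and unchanged by tensoring by line bundles.}
\end{equation}
The right hand side of Theorem \ref{main} has the same properties.

\subsection{Pairs}\label{pairs}
Let $\cU$ be either a line bundle on $E$ or the skyscraper sheaf $\cO_0$. Let $\cA$ be a line bundle on $S$ and set
$$
V(F):=R\Gamma\big(X,F\otimes(\cA\boxtimes\cU)\big).
$$
We take $\cA$ (and $\cU$, if it is a line bundle) very positive. Then $V$ is a nonzero vector space in degree 0 on every sheaf in $\mathfrak M_\gamma$ and on its Jordan-H\"older factors. Write $\chi$ for its dimension in class $\gamma$.

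There is an autoequivalence $\Psi$ of $D^b(E)$ with $R\Gamma(\,\cdot\otimes\cU)=\Psi(\,\cdot\,)|_0$: the identity if $\cU=\cO_0$, and otherwise $\otimes\,\cU$ followed by the Fourier-Mukai transform. Let $A_\cU\subset A$ be the elliptic curve which $\Psi$ conjugates to $\Pic^0(E)$. The Poincar\'e bundle is trivialised at $0$, so the action of $A_\cU$ lifts to $V$.

A \emph{pair} is a sheaf $F\in\mathfrak M_\gamma$ together with $0\ne s\in V(F)$ lying in no $V(F_1)$ with $F_1\subsetneq F$ of the same reduced Hilbert polynomial. The GIT construction of \cite[Section 12.1]{JS} gives a fine projective moduli space $\cP$ of pairs, on which $A_\cU$ acts. By \cite{La} it works in projective families in mixed characteristic too. The constructions up to Lemma \ref{cos} are made in such a family, relative to an affine base $B$.

Let $R=R\mathcal Hom_\pi(\mathbb F,\mathbb F)$, where $\mathbb F$ is the universal sheaf and $\pi$ the projection to $\cP$. The scheme $\cP$ is open in the total space of $V$ over $\mathfrak M_\gamma$. It therefore has a derived structure, with tangent complex $\TT$ in an exact triangle
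$$
V\longrightarrow\TT\longrightarrow R[1]\xrightarrow{\ s\ }V[1].
$$
Stability makes $s\colon\Hom(F,F)\to V(F)$ injective. So $\TT$ has amplitude $[0,2]$, with $\Ext^3(F,F)$ in degree 2. We remove this term by the symmetrised pullback of \cite{Liu, KLT}.

Choose a Jouanolou torsor $Y\to\cP$: an affine scheme which is a torsor under a vector bundle. Pullback to $Y$ is an isomorphism on Chow groups and on the Grothendieck group $G_0$ of coherent sheaves. The Serre dual of $s$ is a map $V^\vee[-2]\to R[1]$, onto in degree 2. On the affine scheme $Y$ it lifts uniquely to $\TT$. The cone $\TT'$ of this lift has amplitude $[0,1]$ and sits in a triangle
$$
V\longrightarrow\TT'\longrightarrow\TT^\vee[-1].
$$
Splitting $\LL_{Y/B}\cong\LL_{\cP/B}|_Y\oplus\Omega_{Y/\cP}$ we get a perfect obstruction theory
\begin{equation}\label{pot}
\EE:=(\TT')^\vee\oplus\Omega_{Y/\cP}\longrightarrow\LL_{Y/B}.
\end{equation}
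Its obstruction sheaf is the pullback of $h^0(\TT^\vee)=\Omega_{\cP/B}$. The $K$-theory class of $\TT'$ is the pullback of the rank 0 class
$$
T:=V-V^\vee-R.
$$
On an affine open subset of $\cP$ the same construction gives a \emph{symmetric} perfect obstruction theory, with the same identification of the obstruction sheaf \cite[Section 2]{KLT}.

Let $\eta$ be the vector field on $\cP$ given by a generator of $\operatorname{Lie}A_\cU$. Contraction with $\eta$ is a cosection $\sigma\in h^{-1}(\EE)$ of the obstruction sheaf.

\begin{lem}\label{cos}
Up to a unit, the restriction of $\sigma$ to $\TT$ is the map to $H^2(\cO_S)[-1]$ given by the derivative of $F\mapsto\det R\pr_{S*}(F\otimes\cU)$.
\end{lem}

\begin{proof}
Apply $\Psi$, which preserves Serre duality. We may then assume $\cU=\cO_0$, with $\mathbb F$ now a perfect complex. The derivative of the determinant is the trace \cite{STV}, so the map in question is $R[1]\to R\Gamma(\cO_X)[1]\to H^2(\cO_S)[-1]$. Its Serre dual is $\mathrm{id}\otimes H^1(\cO_E)\to R[1]$, which is the infinitesimal action of $\Pic^0(E)$.
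\end{proof}

Return to $B=\Spec\C$. With $c_F$ denoting Fulton's Chern class, define
\begin{equation}\label{Pdef}
\sP(\gamma):=\int_{\cP}\delta^*[\pt]\cdot c(T)^{-1}\cap c_F(\cP).
\end{equation}

\begin{prop}\label{PDT}
The number $\sP(\gamma)$ is invariant under deformations of $(S,E)$ which keep $H,\,\cA$ ample and $\gamma$ algebraic, and
$$
\sP(\gamma)=(-1)^{\chi-1}\chi\,(\xi\cdot H)^2\,\DT(\gamma).
$$
In particular, taking $\cA$ to be a multiple of $H$, we see that $\DT(\gamma)$ is deformation invariant.
\end{prop}

\begin{proof}
Work over a smooth affine curve. The determinants of $F|_{S\times0}$ and $R\pr_{S*}F$ map the derived moduli space to two copies of the derived Picard stack of $S$. Base change to the classical Picard stacks, as in \cite{STV}. By the proof of Lemma \ref{cos} the map $\Ext^2(F,F)\to H^2(\cO_S)^{\oplus2}$ is dual to $\operatorname{Lie}A\to\Ext^1(F,F)$. This is injective because $A\to E^2$ is \'etale. So the base change removes $\cO^{\oplus2}[-1]$ from $\TT$ without changing $h^2$. Taking the cone on $V^\vee[-2]$ as before gives a relative perfect obstruction theory on $Y$ of class $T+\cO^{\oplus2}+T_{Y/\cP}$. By Siebert's formula \cite{Si} its virtual cycle on each fibre is the pullback of the 2-dimensional part of $c(T)^{-1}\cap c_F(\cP)$. This proves deformation invariance.

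Next embed $\cP$ in $U=\mathbb P^N\times E^2$, using $\delta$ for the second factor. Let $C\subset\Omega_U|_\cP$ be the characteristic cycle of the Behrend function $\nu_\cP$. The obstruction cone of a symmetric obstruction theory has cycle $C$ \cite[Section 4]{Be}. This is a local statement, so it applies to \eqref{pot}, and Siebert's formula gives
$$
c(T)^{-1}\cap c_F(\cP)=c(\Omega_U)\cap s(C).
$$
For general $z\in E^2$ the slice $\mathbb P^N\times\{z\}$ is non-characteristic for $C$. So $C|_z$ projects finitely to $\Omega_{\mathbb P^N}$, preserving its Segre class. Its image is the characteristic cycle of the restriction of $\nu_\cP$, with no sign because the codimension is even. By the index theorem \cite[Chapter IX]{KS},
$$
\sP(\gamma)=\int_{\delta^{-1}(z)}\nu_\cP\,de.
$$

Finally, any element of $V(F)$ lies in $V(F_1)$ for a smallest subobject $F_1\subset F$ in the category of semistable sheaves of our reduced Hilbert polynomial. This gives the Hall algebra identity
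$$
1+\sum_\alpha[\cP_\alpha]\ =\ \exp\Big(\sum_\alpha\mathsf L^{\chi(\alpha)}\epsilon_\alpha\Big)*\exp\Big(-\sum_\alpha\epsilon_\alpha\Big).
$$
By the Baker-Campbell-Hausdorff formula, $[\cP_\gamma]$ is $(\mathsf L^\chi-1)\epsilon_\gamma$ plus products and Poisson brackets of two or more elements $(\mathsf L-1)\epsilon_\alpha$. These integrate to zero by Lemma \ref{conv}. Since $\nu_\cP=(-1)^\chi\nu_{\mathfrak M}$, the first term gives the formula.
\end{proof}

\section{Localisation in mixed characteristic}\label{loc}

Let $k$ be an algebraically closed field of characteristic $p$ and $W$ its ring of Witt vectors. Let $\overline K$ be an algebraic closure of $W[1/p]$, with $\val(p)=1$. Set $B=\Spec W[[a_1,a_2]]$. We fix the following data.
\begin{itemize}
\item A closed subscheme $G\subset B$, finite over $W$, with reduced generic fibre.
\item Functions $f,g$ on $B$ with $fg|_G=0$ and no common zero in $G(\overline K)$.
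\item A projective $G$-scheme $\cP$ with a $\mu_p$ action over $G$, and a map $\delta\colon\cP\to\cE^2$ for an elliptic curve $\cE/W$.
\item An equivariant class $T\in K^0(\cP)$ of rank 0, whose fixed part $T^\fix$ on $\cP^{\mu_p}$ also has rank 0.
\end{itemize}
Let $Y\to\cP$ be the pullback of a Jouanolou torsor over the projective scheme $\cP/\mu_p$. It is affine, and $Y^{\mu_p}$ is the inverse image of $\cP^{\mu_p}$.

For $\zeta\in G(\overline K)$ let $\sP(\zeta)$ and $\sP^\fix(\zeta)$ be the numbers \eqref{Pdef} for $(\cP_\zeta,T)$ and $(\cP^{\mu_p}_\zeta,T^\fix)$. Give $\zeta$ the weight
$$
\wt(\zeta):=\begin{cases}\ \ \,\val g(\zeta)&\text{if }f(\zeta)=0,\\-\val f(\zeta)&\text{if }g(\zeta)=0.\end{cases}
$$

\begin{thm}\label{locthm}
Let $\EE\to\LL_{Y/B}$ be an equivariant perfect obstruction theory with $[\EE^\vee]=T+T_{Y/\cP}$. Let $\sigma\in h^{-1}(\EE)$ be an invariant cosection such that
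\begin{enumerate}
\item[(a)] $\sigma$ maps to the class of the equation $fg$ in $h^{-1}(\LL_{Y/B})$,
\item[(b)] the scheme $Z=\{\sigma=f=g=0\}\subset Y$ is contained in $Y^{\mu_p}$, and
\item[(c)] the moving part of the Zariski tangent space of $Y$ has the same dimension $\varepsilon$ modulo $2$ at all closed points of $Z$.
\end{enumerate}
Then
$$
\sum_{\zeta\in G(\overline K)}\wt(\zeta)\big(\sP(\zeta)-(-1)^\varepsilon\,\sP^\fix(\zeta)\big)=0.
$$
\end{thm}

The proof combines Hochster's $\theta$-invariant \cite{Ho} with cosection localisation \cite{KL}, in its formulation by spinor complexes \cite{PV, OT}.

For a $G$-scheme $\cP$ write $\cP_0=\{f=g=0\}$. Any coherent sheaf $\cG$ on $\cP$ is a 2-periodic complex with differentials $f$ and $g$. So
$$
\theta(\cG):=[\ker f/g\cG]-[\ker g/f\cG]
$$
defines a homomorphism $G_0(\cP)\to G_0(\cP_0)$. It commutes with flat pullback and with tensoring by vector bundles. When $\cP$ is proper, cohomology on $\cP_0$ has finite length over $W$, and we use this length to define $\chi$.

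\begin{lem}\label{theta}
For $\cP$ proper and $\kappa\in G_0(\cP)$ we have $\chi(\theta\kappa)=\sum_\zeta\wt(\zeta)\chi(\kappa_\zeta)$. If $G'=\{fg=h=0\}$ is contained in $G$, for a function $h$ on $B$, then $\sum_{\zeta\in G'(\overline K)}\wt(\zeta)=0$.
\end{lem}

\begin{proof}
It is enough to treat the structure sheaf $\cG$ of an integral subscheme. If $f$ and $g$ both vanish on it then both sides are zero. Otherwise, by symmetry, suppose that $f=0$ and $g$ is injective. Then $\theta\cG=[\cG/g\cG]$ has Euler characteristic
$$
\sum_i(-1)^i\val\det\big(g\,\big|\,H^i(\cG)[1/p]\big)=\sum_\zeta\wt(\zeta)\chi(\cG_\zeta).
$$
For the second claim, $\dim G'\le1$ implies that $fg$ is a nonzerodivisor modulo $h$. Hence $\theta(\cO_{G'})=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{locthm}]
\emph{Step 1: a global chart.} A $\mu_p$ action on an affine scheme is a $\Z/p$-grading, so all the choices below can be made equivariantly. Embed $Y$, with ideal $I$, in an affine space over $B$ with a linear action. Let $U$ be the spectrum of the $I$-adic completion of its coordinate ring. Since $Y$ is affine we can write $\EE=[Q^\vee\to\Omega|_Y]$, with $\Omega$ the cotangent bundle of the affine space and $Q^\vee\to I/I^2$ onto.

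Lift the projective module $Q$ to $U$, and this surjection to a section $s$ of $Q$. By Nakayama's lemma $s$ cuts out $Y$. Lift $\sigma$ to a section of $Q^\vee$. By (a) we have $\sigma(s)-fg\in I^2$, so after changing the lift by an element of $IQ^\vee$,
$$
\sigma(s)=fg.
$$

Let $\cO^\vir\in G_0(Y)=G_0(\cP)$ be the alternating sum of the Koszul homology sheaves $H_i$ of $s$. Define $\cO^\vir_\fix\in G_0(Y^{\mu_p})$ in the same way from $Q^\fix$ over $U^{\mu_p}$.

Since $\zeta$ is a reduced point of the regular surface $B[1/p]$, the normal cone of $Y_\zeta$ in $U$ is $\mathbb A^2$ times its normal cone in the fibre of $U$ over $\zeta$. So by Siebert's formula the Riemann-Roch class of $\cO^\vir$ on $\cP_\zeta$ is the 2-dimensional part of $c(T)^{-1}\cap c_F(\cP_\zeta)$, plus terms of lower dimension. With $\alpha=\delta^*[\cO_\pt]\in K^0(\cP)$ this gives
\begin{equation}\label{RR}
\chi\big((\alpha\cdot\cO^\vir)_\zeta\big)=\sP(\zeta),\qquad
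\chi\big((\alpha\cdot\varrho\cdot\cO^\vir_\fix)_\zeta\big)=\sP^\fix(\zeta)
\end{equation}
for any $\varrho\in K^0(Y^{\mu_p})_\Q$ of rank 1.\smallskip

\emph{Step 2: the spinor complex.} On $U$ consider the 2-periodic complex
$$
\Sigma=\Lambda^\bullet(Q\oplus\cO)^\vee,\qquad d=\iota_{(s,f)}+(\sigma,-g)\wedge,\qquad d^2=\sigma(s)-fg=0.
$$
Its differential is Clifford multiplication by the isotropic section $\mathbf s=(s,f,\sigma,-g)$ of $\mathbf Q=(Q\oplus\cO)\oplus(Q\oplus\cO)^\vee$, whose zero scheme is $Z$. The Clifford relations show that the ideal of $Z$ annihilates its homology. So it has a class $[\Sigma]\in G_0(Z)$.

Filter $\Lambda^\bullet Q^\vee$ by the canonical truncations of the Koszul complex. These are preserved by $\sigma\wedge$. Each graded piece is an extension of $H_i$ by a contractible factorisation of $fg$. Therefore
\begin{equation}\label{spin}
[\Sigma]=-\theta(\cO^\vir)\quad\text{in }G_0(Y_0).
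\end{equation}
By (b) the analogous complex $\Sigma^\fix$ on $U^{\mu_p}$ also has a class in $G_0(Z)$, and this maps to $-\theta(\cO^\vir_\fix)$.\smallskip

\emph{Step 3: comparison on the normal cone.} Let $t$ be the parameter on the deformation of $U$ to the normal cone $C_{Z/U}$. The section $\mathbf s/t$ is regular and isotropic, with zero scheme $Z\times\mathbb A^1$. Its spinor complex has a class in $G_0(Z\times\mathbb A^1)$ whose restrictions to $t=0$ and $t=1$ agree. So $[\Sigma]$ can be computed using the tautological section on $C_{Z/U}\subset\mathbf Q|_Z$. The same holds for $[\Sigma^\fix]$.

Let $N$ be the normal bundle of $U^{\mu_p}$. By (b) and the linearity of the action,
$$
C_{Z/U}\ =\ C_{Z/U^{\mu_p}}\times_ZN|_Z\ \subset\ \mathbf Q^\fix|_Z\oplus\mathbf Q^\mov|_Z.
$$
The inclusion respects the two factors because it is equivariant. Thus $N|_Z$ is an isotropic subbundle of $Q^\mov\oplus(Q^\mov)^\vee$. It is maximal, since $\rk N-\rk Q^\mov=\rk T-\rk T^\fix=0$.

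Let $\cL\subset\Lambda^\bullet(Q^\mov)^\vee|_Z$ be the annihilator of $N$. We use three facts about pure spinors, valid in any characteristic \cite[Chapter III]{Ch}. The sheaf $\cL$ is a line subbundle; it satisfies $\cL^2\cong\det N\otimes\det(Q^\mov)^\vee$; and its parity at a point is that of
$$
\dim\big(N\cap(Q^\mov)^\vee\big)=\dim\ker\big(ds\colon N\to Q^\mov\big)\equiv\varepsilon.
$$
Locally on $Z$ we can choose an isotropic complement to $N$. This identifies the tautological spinor complex on the total space of $N$ with the Koszul resolution of $\cL$ on the zero section. So, as a complex of $\cO_Z$-modules, it is locally homotopy equivalent to its subcomplex $\cL$. Tensoring with the fixed factor gives
$$
[\Sigma]=(-1)^\varepsilon\,\cL\cdot[\Sigma^\fix]\quad\text{in }G_0(Z).
$$

In $K^0(Z)_\Q$ the class $\cL$ is the unique unipotent square root of $\cL^2$. It is therefore the restriction of the unipotent square root $\varrho\in K^0(Y^{\mu_p})_\Q$ of $\det N\otimes\det(Q^\mov)^\vee$. By \eqref{spin},
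$$
\theta(\cO^\vir)=(-1)^\varepsilon\,\theta(\varrho\cdot\cO^\vir_\fix)\quad\text{in }G_0(Y_0)_\Q=G_0(\cP_0)_\Q.
$$
Multiply by $\alpha$, take $\chi$, and apply Lemma \ref{theta} and \eqref{RR}.
\end{proof}

\section{The multiple cover formula}\label{mcf}

\subsection{Lifts of an ordinary $K3$ surface}
A $K3$ surface $S_0/k$ is \emph{ordinary} if Frobenius acts bijectively on $H^2(\cO_{S_0})$. By \cite{De} its deformation space is $\operatorname{Spf}W[[t_1,\dots,t_{20}]]$. A line bundle $D$ extends, uniquely, over the zero scheme of one equation $h_D$. The first order obstruction to extending it is cup product with $c_1(D)$. We need two properties of ordinary $S_0$.
\begin{enumerate}
\item[(O1)] The map $c_1\colon\Pic S_0\otimes k\to H^1(\Omega^1)$ is injective \cite[Proposition 10.3]{GK}. So the $h_D$, for $D$ in a basis of a primitive sublattice, are part of a system of coordinates.
\item[(O2)] If $p\nmid n$ then $h_{nD}$ is a unit times $h_D$. If $pD$ extends to a deformation over $k[[t]]$ then so does $D$.
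\end{enumerate}
The first part of (O2) holds because obstructions are additive. For the second, suppose $D$ extends modulo $t^n$ with obstruction $o\ne0$ at the next order. Lift its transition functions; their coboundary is $1+t^no+\cdots$. Their $p$th powers have coboundary $1+t^{pn}o^p+\cdots$. So $pD$ is obstructed by the Frobenius image of $o$, which is nonzero.

\begin{lem}\label{exist}
Let $M$ be an even hyperbolic lattice of rank $\le5$. In each characteristic $p$ there is an ordinary $K3$ surface $S_0$ with $\Pic S_0\cong M$.
\end{lem}

\begin{proof}
For $a\ne0$ the Weierstrass equation $y^2+atxy=x^3+t^5+t^7$ has fibres of type $\mathrm{II}^*$ at $t=0,\infty$. Its discriminant has at most 4 other zeros, so it is minimal and defines a $K3$ surface. Its Hasse invariant is the coefficient of $(txy)^{p-1}$ in the $(p-1)$th power of the equation. This is monic in $a$, so the surface is ordinary for general $a\in\overline{\mathbb F}_p$.

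The Picard lattice contains the even unimodular lattice of signature $(1,9)$, in which $M$ embeds primitively \cite[Theorem 1.12.4]{Ni}. After reflections $M$ contains a nef and big class. So the equicharacteristic deformation preserving $M$ is algebraisable \cite[Proposition 2.1]{Mau}. By (O1) its base is smooth of dimension $20-\rk M$. Let $S_0$ be the geometric generic fibre. Its Picard group is a primitive sublattice of that of the special fibre by (O2), so it equals $M$ by (O1).
\end{proof}

We may thus take $k$ of cardinality at most that of $\C$, and identify $\overline K$ with $\C$. Put $L=\Z\beta+\Z\beta'$. Suppose we are in the following situation.
\begin{equation}\label{sit}
\parbox{0.82\textwidth}{The lattice $M=\Pic S$ has rank $\le5$ and $L$ has rank 2. There is a primitive sublattice $M'\subset M$, containing an ample class, such that $M'\oplus L$ has finite index in $M$.}
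\end{equation}
Replace $H$ by a multiple lying in $M'\oplus L$. Choose $S_0$ as in Lemma \ref{exist}, with the ample cones of $S$ and $S_0$ identified.

\begin{lem}\label{family}
There is a projective deformation $\cS$ of $S_0$ over $B=\Spec W[[a_1,a_2]]$, to which $M'$ extends, with these properties. The locus $G=\{h_\beta=h_{\beta'}=0\}$ is finite over $W$ with reduced generic fibre. For $\zeta\in G(\overline K)$ we have
$$
M'\oplus L\ \subset\ \Pic\cS_\zeta\ \subset\ M,
$$
and $\Pic\cS_\zeta=M$ for exactly one point $\zeta_0$.

If $b$ is part of a basis of $L$ and $b/p\in M$, then $h_b=fg$ with $f=h_{b/p}$. These $f,g$ have no common zero in $G(\overline K)$, and $\wt(\zeta_0)=1$.
\end{lem}

\begin{proof}
By (O1) the deformations preserving $M'$ form a projective family over $\Spec W[[a_1,a_2,\mathbf t]]$, where $M$ extends precisely over $a_1=a_2=0$. By (O2), $M$ extends over any $k[[t]]$-point of the locus $h_\beta=h_{\beta'}=0$. So this locus is finite over $W[[\mathbf t]]$, and flat because it is a complete intersection.

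In characteristic 0 the classes $c_1(\beta),c_1(\beta')$ are independent modulo $c_1(M')$. So there $dh_\beta,dh_{\beta'}$ are independent and the locus is reduced. It is therefore generically \'etale over $W[[\mathbf t]]$. Define $B$ by giving $\mathbf t$ values in $pW$ outside the branch locus. Specialisation embeds $\Pic\cS_\zeta$ in $M$ as $\{D:h_D(\zeta)=0\}$, and $\zeta_0$ is the point $a_1=a_2=0$.

Wherever $b/p$ extends so does $b$, so $f$ divides $h_b$. As $h_b$ is one of two equations for the reduced point $\zeta$, its factors cannot both vanish there. Along the section $a_1=a_2=0$ the first order obstruction for $b$ is $p$ times that for $b/p$. Since $dh_b=g\,df\ne0$ there, $\val g(\zeta_0)=1$.
\end{proof}

\subsection{Fixed pairs}
Suppose $L$ is not primitive in $M$. After replacing $w$ by $w+jv$, as \eqref{twist} allows, there is a prime $p$ for which we are in one of two cases:
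$$
\text{(I)}\ \ p\mid\beta,\ \text{ and we set }\bar\gamma=(v/p,\,w);\qquad
\text{(II)}\ \ p\mid\beta',\ \text{ and we set }\bar\gamma=(v,\,w/p).
$$
Write $\bar\gamma=(\bar v,\bar w)$. Take the family of Lemma \ref{family}, and write $\DT_\zeta$ for the invariants of the product of $\cS_\zeta$ with any elliptic curve. Set $\DT_\zeta(\bar\gamma)=0$ if $\bar\gamma$ is not integral on $\cS_\zeta$.

\begin{thm}\label{rel}
We have
$$
\sum_{\zeta\in G(\overline K)}\wt(\zeta)\left(\DT_\zeta(\gamma)-\frac{(-1)^{v\cdot w-\bar v\cdot\bar w}}p\,\DT_\zeta(\bar\gamma)\right)=0.
$$
\end{thm}

\begin{proof}
Choose an elliptic curve $\cE/W$ with ordinary reduction, so its formal group is $\widehat{\mathbb G}_m$.
\begin{itemize}
\item In case (I) let $\cU=\cO_0$. Let $\phi\colon\bar\cE\to\cE$ be the \'etale $\Z/p$ cover dual to $\mu_p\subset\Pic^0(\cE)$.
\item In case (II) let $\phi\colon\cE\to\bar\cE=\cE/\mu_p$. Let $\cU=\phi^*\bar\cU$ have large degree, and take $\lambda$ divisible by $p$.
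\end{itemize}
Take $\cA\in M'$ and let $\cP$ be the space of pairs on $\cS\times_W\cE$ over $B$. It lies over $G$, where $H$ is defined, because $\beta$ and $\beta'$ are determinants of complexes built from $F$. The group $\mu_p\subset A_\cU$ acts on it, by tensor product in case (I) and by translation in case (II).

The determinant of $R\pr_{S*}(F\otimes\cU)$ is $b=\beta$ in case (I) and $b=\beta'+(\deg\cU)\beta$ in case (II). It is part of a basis of $L$ and divisible by $p$ in $M$. Factor $h_b=fg$ as in Lemma \ref{family}. We apply Theorem \ref{locthm} to the obstruction theory \eqref{pot} and the cosection $\sigma$ of Lemma \ref{cos}.\smallskip

\emph{Condition} (a). The component of the Picard scheme of $\cS/B$ through $b$ is $\{h_b=0\}$. Its obstruction theory maps $H^2(\cO_\cS)^\vee$ onto $(h_b)/(h_b^2)$. So by Lemma \ref{cos} we can scale $\sigma$ by a unit so that it maps to $h_b$.\smallskip

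\emph{Condition} (b). The vector field $\eta$ vanishes on the image of $Z$, and so does some $p^n$. Modulo $p^n$, and up to a unit, $\eta$ generates the action of $\mu_{p^n}\subset A_\cU$. On an invariant affine open subset it multiplies a function of weight $j$ by $j$. So functions of weight prime to $p$ vanish on $Z$. These generate the ideal of $\cP^{\mu_p}$.\smallskip

\emph{The fixed locus.} Pairs have no automorphisms. So a family of fixed pairs is a family of $\mu_p$-equivariant sheaves with an invariant section. In case (II), descent gives $F=\phi^*\bar F$. In case (I) an equivariant structure is, \'etale locally on $\cE$, a grading of $F$ by the sheets of $\phi$, so $F=\phi_*\bar F$. In both cases $\bar F$ has class $\bar\gamma$. In particular the fixed locus is empty wherever $\bar\gamma$ is not integral.

The invariant part of $V(F)$ is $V(\bar F)$, formed using $\cO_0$ or $\bar\cU$ on $\bar\cE$. It has dimension $\bar\chi=\chi/p$. In case (I) the weight decomposition of $R$ is
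\begin{equation}\label{wts}
R\Hom(F,F)=\bigoplus_{t\in\ker\phi}R\Hom(\bar F,t^*\bar F).
\end{equation}
The same holds in case (II) after applying $\Psi$, which turns $\phi^*$ into pushforward along the dual isogeny. Hence $T^\fix$ is the class $T$ for $\bar\gamma$, and has rank 0.

In characteristic 0 the Harder-Narasimhan filtration of $F$ is invariant under $\mu_p$. So is the smallest subobject through which $s$ factors. Thus $(F,s)$ is a pair if and only if $(\bar F,s)$ is a pair for the corresponding polarisation. So $\cP_\zeta^{\mu_p}$ is the space of pairs of class $\bar\gamma$ on $\cS_\zeta\times\bar\cE$. On it $\delta$ is the composition of the map $\delta$ for $\bar\gamma$ with a map $\bar\cE^2\to\cE^2$ of degree $p^2$. Since $\bar\xi=\xi/p$, Proposition \ref{PDT} gives
\begin{equation}\label{both}
\begin{aligned}
\sP(\zeta)&=(-1)^{\chi-1}\chi\,(\xi\cdot H)^2\,\DT_\zeta(\gamma),\\
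\sP^\fix(\zeta)&=(-1)^{\bar\chi-1}\frac\chi p\,(\xi\cdot H)^2\,\DT_\zeta(\bar\gamma).
\end{aligned}
\end{equation}

\emph{Condition} (c). The tangent space to $\cP$ is an extension of $\Ext^1(F,F)$ by $V(F)/\Hom(F,F)$. By \eqref{wts} its moving part has dimension
$$
\chi-\bar\chi+\sum_{t\ne0}\big(\dim\Ext^1(\bar F,t^*\bar F)-\dim\Hom(\bar F,t^*\bar F)\big).
$$
For $p$ odd, Serre duality shows that the terms $t$ and $-t$ add up to $\chi(\bar F,t^*\bar F)=0$ modulo 2. For $p=2$ the single term is $\bar v\cdot\bar w$ modulo 2, by Lemma \ref{parity} below. (Autoequivalences of the elliptic curve preserve this parity because the Mukai lattice is even.) So for all $p$,
$$
\varepsilon\equiv\chi-\bar\chi+v\cdot w-\bar v\cdot\bar w.
$$
Substituting this and \eqref{both} into Theorem \ref{locthm} gives the result.
\end{proof}

\subsection{The sign in characteristic 2}
The next lemma is an analogue of the invariance of the parity of a theta characteristic \cite{Mu}.

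\begin{lem}\label{parity}
Let $X=S\times E$ over an algebraically closed field $k$ of characteristic 2, and let $t$ be translation by a point of $E$ of order 2. For any perfect complex $F$ of class $(v,w)$,
$$
e(F):=\sum_{i\le1}\dim\Ext^i(F,t^*F)\ \equiv\ v\cdot w\pmod2.
$$
\end{lem}

\begin{proof}
First we show that $e$ is constant modulo 2 in a family over a discrete valuation ring $O\supset k$. Let $C$ be a minimal complex of free $O$-modules computing $R\Hom(F,t^*F)$. Since $t$ acts freely, $R\Gamma(\cO_X)\otimes O$ is computed by a complex $D$ of free $O[\Z/2]$-modules in degrees $0,\dots,3$.

Restricting from $X\times X$ to the graph of $t$ and taking the trace gives a pairing
$$
m\colon C\otimes C\longrightarrow D
$$
in the equivariant derived category, where $\Z/2$ swaps the factors on the left. The terms of $C\otimes C$ are free over $O$ and those of $D$ are coinduced. So $m$ is represented by an equivariant chain map.

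Let $\int\colon D^3\to O$ be the trace on $H^3(\cO_X)$. By Serre duality and minimality, $\int m$ pairs $C^1$ and $C^2$ perfectly. As $\int$ is invariant and $D^3$ is free, $\int=\ell\circ(1+t)$ for some $O$-linear $\ell$. For $a\in C^1$ the element $m(a\otimes a)\in D^2$ is invariant, so it equals $(1+t)c$ for some $c$. Then
$$
\int m(a\otimes da)=\ell\,m(a\otimes da+da\otimes a)=\ell\,d\,m(a\otimes a)=\int dc=0.
$$
Thus $d\colon C^1\to C^2$ is alternating and has even rank. Modulo 2, this rank is the difference between the values of $e$ on the special and generic fibres.

Scaling an extension class to zero now shows that for an exact triangle $F_1\to F\to F_2$,
$$
e(F)\equiv e(F_1\oplus F_2)\equiv e(F_1)+e(F_2)+\chi(F_1,F_2),
$$
by Serre duality. By Riemann-Roch, $\chi(F_1,F_2)\equiv v_1\cdot w_2+v_2\cdot w_1$. So $e+v\cdot w$ is a homomorphism $K^0(X)\to\Z/2$. The group $K^0(X)$ is generated by line bundles, points and integral curves, on all of which $v\cdot w$ is even.

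For a line bundle $e$ is 0 or 2, and for a point it is 0. Let $\Gamma$ be an integral curve with $t\Gamma\ne\Gamma$. Then $R\Hom(\cO_\Gamma,\cO_{t\Gamma})$ is a sum over the points $x\in\Gamma\cap t\Gamma$, and the summands at $x$ and $tx$ are Serre dual. Together they contribute the local intersection multiplicity of $\Gamma$ and $t\Gamma$ at $x$, modulo 2. This is zero for two curves in a smooth 3-fold.

Finally suppose $t\Gamma=\Gamma$. A general complete intersection of high degree through $\Gamma$ has cycle $\Gamma+\Gamma'$, with no component of $\Gamma'$ invariant under $t$. Its structure sheaf is a combination of line bundles in $K^0(X)$. So this case follows from the others.
\end{proof}

\subsection{Induction}

\begin{prop}\label{reduce}
If Theorem \ref{main} holds whenever $\beta,\beta'$ span a primitive rank 2 sublattice of $\Pic S$, then it holds in general.
\end{prop}

\begin{proof}
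For a hyperbolic lattice of rank $\le5$, the complex $K3$ surfaces whose Picard group contains it primitively, with a given class ample, form a connected family \cite{Ni, Do}. We use this together with Proposition \ref{PDT}.

Let $M_0$ be the saturation of $\langle H,\beta,\beta'\rangle$. Deform $S$ to have Picard lattice the orthogonal sum $M=M_0\oplus\Z\ell_1\oplus\Z\ell_2$, with $\ell_i^2\ll0$. Then $H$ is still ample and generic for $v$. Tensor $\gamma$ by $\ell_1$. Since $\xi\ne0$, the new $\beta,\beta'$ are linearly independent. They are also independent of the ample class $nH+\ell_2$, $n\gg0$. So we are in situation \eqref{sit}.

We now induct on $[M:M'\oplus L]$, over all data satisfying \eqref{sit} and the hypotheses of Theorem \ref{main}. If $L$ is primitive there is nothing to prove. Otherwise we apply Theorem \ref{rel}. The term $\DT_{\zeta_0}(\gamma)=\DT(\gamma)$ has coefficient 1. Every other term has smaller index and satisfies the hypotheses, so it is known by induction. It remains to check that the right hand side of Theorem \ref{main} satisfies the same relation.

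Let $z=v$ in case (I) and $z=w+(\deg\cU)v$ in case (II), so that $c_1(z)=b$. The overlattices for $\bar\gamma$ are the overlattices $\Lambda$ for $\gamma$ which contain $z/p$. They have the same distinguished basis, and index smaller by a factor of $p$. So these terms cancel in the bracket. What is left of the sum is
$$
(-1)^{v\cdot w+1}\sum_{\substack{\Lambda\subset\Z\oplus M\oplus\Z\\ z/p\,\notin\Lambda}}
\frac{c\big(\frac12w_\Lambda^2,\frac12v_\Lambda^2,v_\Lambda\cdot w_\Lambda\big)}{[\Lambda:\Z v+\Z w]}
\sum_{\zeta\,:\,c_1(\Lambda)\subset\Pic\cS_\zeta}\wt(\zeta).
$$
Such a $\Lambda$ has a basis $z/n,\,z'$ with $p\nmid n$. By (O2) the locus where $c_1(\Lambda)$ extends is $\{h_b=h_{c_1(z')}=0\}\subset G$. So each inner sum vanishes by Lemma \ref{theta}.
\end{proof}

\section{Computation on $S$}\label{prim}

Now suppose that $\beta,\beta'$ span a primitive rank 2 sublattice. By \eqref{twist} we may assume $-r<r'\le0$. Write $v^2=2n-2$ with $n\ge2$, and $v\cdot w=m$. We must show
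\begin{equation}\label{goal}
\DT(v,w)=(-1)^{m+1}c\big(\tfrac12w^2,\,n-1,\,m\big).
\end{equation}

Among deformations of $S$ preserving $H,\beta,\beta'$, those with an algebraic class $D$ such that $D\cdot\beta=1$ are dense. Genericity of $H$ is an open condition. So we may assume such a $D$ exists. Since $\beta$ is primitive and $H$ is generic, $\mu$-semistable sheaves of class $v$ are $\mu$-stable \cite[Theorem 4.C.3]{HL2}. They form a fine moduli space $M_S(v)$ of dimension $2n$.

By Lemma \ref{suit}, $\cM_\gamma$ consists of the torsion free sheaves with stable generic fibre. These are stable, so $\DT(v,w)$ is the degree of the reduced virtual cycle of $[\cM_\gamma/A]$ \cite{Be, Ob3}. In this setting Nesterov and Oberdieck prove \cite{Ne}, \cite[Theorem 1.5]{Ob1} that for any $F\in M_S(v)$,
\begin{equation}\label{NO}
\DT(v,w)=\GW\big(M_S(v),w\big)-(-1)^m\,e(S^{[n]})\,e^\vir\big(\Quot(F,-w)\big).
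\end{equation}
(Their sum over divisors has one term, since $v,w$ span a primitive sublattice.) Here $\GW$ is the reduced count of genus 1 stable maps with the $j$-invariant of $E$, in the curve class $-\langle w,\cdot\,\rangle\in(v^\perp)^\vee=H_2(M_S(v),\Z)$. The last factor is the virtual Euler characteristic \cite{FG} of the scheme of quotients of $F$ of class $-w$, with its reduced obstruction theory.

We compare with a rank 1 class on a second polarised $K3$ surface $(S_1,H_1)$,
$$
v_1=(1,0,1-n),\qquad w_1=-(0,\beta_1,m),
$$
where $\beta_1$ is primitive, $\beta_1^2=w^2$ and $\beta_1\cdot H_1>0$. This pair has the same Gram matrix as $(v,w)$. It satisfies \eqref{goal} by \cite{OPi, OS1} and \cite[Theorem 1.3]{Ob1}. (If $\beta_1$ is not effective then $\beta_1^2<-2$ and both sides vanish.) So it is enough to match the two terms on the right of \eqref{NO}.

The Gromov-Witten terms agree, as observed in \cite[Section 1.6]{Ob1}. Indeed, some isometry of Mukai lattices takes $(v,w)$ to $(v_1,w_1)$ \cite{Ja}. After reflecting in a vector of square 2 orthogonal to $v_1,w_1$ we may assume it preserves orientation. It then induces a parallel transport operator \cite{Ma1}. Both curve classes have positive degree, $\xi\cdot H/r$ and $\beta_1\cdot H_1$ respectively, on the nef Donaldson class of the polarisation. So both are positive on some ample class. By the global Torelli theorem \cite{Ma2} the two varieties are joined by deformations along which the curve class stays of Hodge type.

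For the Quot schemes we prove the following, which is a case of the statement left conditional in \cite[Theorem 1.6]{Ob1}.

\begin{prop}\label{quot}
Let $F$ be a $\mu$-stable sheaf of class $v$ on a $K3$ surface. Let $u$ be a Mukai vector with $0<\rk u\le\rk v$, $\mu(u)<\mu(v)$ and $c_1(u)$ primitive. Then $e^\vir\big(\Quot(F,v-u)\big)$ depends only on $u^2,\ u\cdot v$ and $v^2$.
\end{prop}

\begin{proof}
Perturb $H$ to be generic for $u$. Consider the framed modules of \cite{HL1}: nonzero maps $\varphi\colon K\to F$ with $K$ torsion free of class $u$. Fix a positive polynomial $\tau$ of degree $\le1$. Writing $P_K$ for the Hilbert polynomial, $(K,\varphi)$ is $\tau$-semistable if every $K'\subset K$ satisfies
$$
\frac{P_{K'}-\tau}{\rk K'}\le\frac{P_K-\tau}{\rk K}\,,\qquad\text{and}\qquad
\frac{P_{K'}}{\rk K'}\le\frac{P_K-\tau}{\rk K}\ \text{ if }\varphi(K')=0.
$$
These have a projective good moduli space. When $\tau$ has large leading coefficient, semistability means that $\varphi$ is injective, so we get $\Quot(F,v-u)$. For small $\tau$ it means that $K$ is stable.

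If $(K,\varphi)$ is semistable then every subsheaf of $\ker\varphi$ has slope $\le\mu(u)<\mu(F)$. So $\mu_{\max}(K)\le\mu(F)$, the sheaves $K$ are bounded independently of $\tau$, and there are finitely many walls.

We also have $\Hom(F,K)=0$. For if $\psi\colon F\to K$ then $\varphi\psi$ is a scalar. Were it nonzero, $F$ would be a summand of $K$, which the ranks and slopes forbid. So $\psi$ maps to $\ker\varphi$ and is zero.

Thus $R\Hom(K,F)$ has amplitude $[0,1]$. Give the stack $\mathfrak X_\tau$ of semistable framed modules its derived structure as an open subset of the total space of this complex. The base is the reduced derived stack of sheaves $K$, obtained by base change to the classical Picard stack. Then $\mathfrak X_\tau$ is quasi-smooth. For large $\tau$ it induces the reduced virtual class and virtual tangent bundle of the Quot scheme.

Let $\tau_0$ be a wall and $\tau$ a nearby value on either side. Harder-Narasimhan filtrations give a $\Theta$-stratification of $\mathfrak X_{\tau_0}$ with open stratum $\mathfrak X_\tau$. The other centres $\mathfrak Z_i$ have proper good moduli spaces. They parametrise sums $(K_1,\varphi)\oplus(K_2,0)$ with $K_1,K_2\ne0$. For a perfect complex $\cG$, the virtual non-abelian localisation theorem \cite[Theorem 5.6]{Ha} (see also \cite{KM}) says that
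$$
\chi(\mathfrak X_{\tau_0},\cG)=\chi(\mathfrak X_\tau,\cG)+\sum_i\chi(\mathfrak Z_i,\cG_i)
$$
for certain perfect complexes $\cG_i$.

On $\mathfrak Z_i$ only $\det K_1\otimes\det K_2$ has been made classical. Doing the same for $\det K_2$ gives a stack $\mathfrak Z_i'$ which is still quasi-smooth, because both traces $\Ext^2(K_j,K_j)\to H^2(\cO_S)$ are onto. The derived Picard stack is the classical one times the spectrum of $\C\oplus\C[1]$. So there is an exact triangle
$$
\cO_{\mathfrak Z_i'}[1]\longrightarrow\cO_{\mathfrak Z_i}\longrightarrow\cO_{\mathfrak Z_i'}.
$$
Since $\cG_i$ has finite dimensional cohomology on $\mathfrak Z_i'$, it follows that $\chi(\mathfrak Z_i,\cG_i)=0$. Now take $\cG$ to be the exterior powers of the cotangent complex. By the virtual Hopf index theorem \cite{FG}, $e^\vir(\mathfrak X_\tau)$ is the same in all chambers.

So take $\tau$ small. If $u^2<-2$ then $\mathfrak X_\tau$ is empty. Otherwise $M_S(u)$ is smooth and projective of dimension $u^2+2$. Over it write $R\Hom(K,F)=[V_0\to V_1]$, using a twisted universal sheaf if necessary. Then $\mathfrak X_\tau\subset\mathbb P(V_0)$ is the zero locus of a section of $V_1(1)$. Pushing down expresses $e^\vir$ as the integral over $M_S(u)$ of a polynomial in the Chern classes of $T_{M_S(u)}$ and $R\Hom(K,F)$. The polynomial depends only on $u^2$ and the rank $-u\cdot v$, and it is unchanged by twisting the universal sheaf.

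When $u^2>0$, such an integral depends only on the Gram matrix of $u,v$. This is the universality theorem of Markman and Oberdieck \cite[Theorem 2.9]{Ob2}. When $u^2=0$, the space $M_S(u)$ is a $K3$ surface and $R\Hom(K,F)$ is a Fourier-Mukai transform of $F$. The integral then involves only $c_2(T_{M_S(u)})=24$ and the discriminant $v^2+2(u\cdot v)^2$ of this transform. When $u^2=-2$ the space is a point.
\end{proof}

We apply this with $u=v+w$. Its rank lies in $(0,r]$, its first Chern class $\beta+\beta'$ is primitive, and $\mu(u)<\mu(v)$ because $\xi\cdot H>0$. The class $u_1=v_1+w_1$ satisfies the same hypotheses. So the last term of \eqref{NO} is the same for $(v,w)$ and $(v_1,w_1)$. This gives \eqref{goal}, and Theorem \ref{main} follows from Proposition \ref{reduce}.

\end{document}
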